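\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\renewcommand{\O}{\Omega}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\uu}{\mathbf{u}}
\newcommand{\vv}{\mathbf{v}}
\newcommand{\yy}{\mathbf{y}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\ee}{\mathbf{e}}
\newcommand{\nn}{\mathbf{n}}
\newcommand{\HH}{\mathbf{H}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\operatorname{Lip}}

\begin{document}

\title[High-dimensional wells beyond singularities]{The Keller--Rubinstein--Sternberg Problem beyond the Singularities of the Interface}
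\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp interface limit of parabolic Ginzburg--Landau systems with two high-dimensional wells through arbitrary singularities of the interface, in every space dimension and without symmetry. The phases follow the level set mean curvature flow, the energy converges to a Brakke flow, and the solutions converge to harmonic map heat flows whose boundary condition holds even at singular points. The potential must have a straight, transversally stable connecting orbit. For the potentials of Lin--Pan--Wang this follows from an explicit open condition on the wells, which is generic for curves in the plane. The convergence holds for all time if the wells have non-positive curvature or the bulk maps have small range. For other wells it holds on a time interval that does not depend on the interface.
\end{abstract}

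\maketitle

\section{Introduction}

Keller, Rubinstein and Sternberg \cite{RSK1,RSK2} modelled fast reaction with slow diffusion by the gradient system
\begin{equation}\label{GL}
\p_t\uu_\e=\Delta\uu_\e-\e^{-2}\p F(\uu_\e),\qquad \uu_\e(x,t)\in\R^n .
\end{equation}
Suppose that $F\ge0$ vanishes exactly on $\mm=\mm_+\sqcup\mm_-$, where $\mm_\pm$ are closed connected submanifolds. Their formal expansion predicts two phases as $\e\to0$, separated by a mean curvature flow (MCF) and occupied by harmonic map heat flows into $\mm_\pm$. Lin--Pan--Wang \cite{LPW} treated the static problem for the potentials
\begin{equation}\label{LPW}
F(\uu)=f(\dist^2(\uu,\mm)),\qquad f(\sigma)=\begin{cases}\sigma&\text{if }\sigma\le\delta_0^2,\\ 2\delta_0^2&\text{if }\sigma\ge2\delta_0^2,\end{cases}
\end{equation}
where the $2\delta_0$-neighborhood of $\mm$ is tubular. They found that the two traces on the interface form a \emph{minimal pair}, that is, they realize $\dist(\mm_+,\mm_-)$. Liu \cite{Liu} proved the dynamical counterpart of this result on any time interval on which the MCF is smooth.

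A closed MCF in $\R^d$ always becomes singular. For the scalar equation there are two theories that go past this time. Evans--Soner--Souganidis \cite{ESS} used the comparison principle to prove convergence to the level set flow of \cite{CGG,ES}; see also \cite{BSS}. Ilmanen \cite{Ilm} used Modica's inequality \cite{Mod} to prove convergence to a Brakke flow. Systems have no comparison principle, and Modica's inequality fails for them in general \cite{Smy}. The introduction of \cite{Liu} singles out the extension of these two theories to systems as unresolved. The purpose of this paper is to extend both, for a class of potentials that contains \eqref{LPW} for an open set of wells.

The rigorous results on high-dimensional wells known to us use either matched expansions \cite{FLWZ,DW} or the modulated energy of Fischer--Laux--Simon \cite{FLS}, as in \cite{LL,Liu,XW}. All of them need a smooth interface. Bronsard--Stoth \cite{BS} obtained a global result for two concentric circles under radial symmetry. For finitely many phases, the global results include the conditional theorem of Laux--Simon \cite{LS}, the convergence of a particular system to a Brakke flow by Laux--Takasao \cite{LT}, and the two-dimensional theory of Dai--Fu--Wang--Wang \cite{DFWW}. Wells of positive dimension bring a further difficulty. The bulk maps exert a pressure of order $\e|\nabla\uu_\e|^2$ on the interface, and one must show that it stays negligible when the interface degenerates.

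We now describe our setting. We work on the flat torus $\T^d$, with $d,n\ge2$. The wells may be points.
\begin{itemize}
\item[(F1)] $F\ge0$ is smooth, $F^{-1}(0)=\mm$, $\ker\p^2F(\pp)=T_\pp\mm$ for $\pp\in\mm$, and $\uu\cdot\p F(\uu)\ge0$ for large $|\uu|$.
\item[(F2)] There is a segment $I$ with endpoints $\pp^\pm\in\mm_\pm$ which meets $\mm$ only at its endpoints, and orthogonally there. Along $I$, the vector $\p F$ is parallel to $I$.
\end{itemize}
Choose coordinates with $\pp^-=0$ and $\pp^+=L\ee$, where $|\ee|=1$. Write
\[
\uu=s\ee+\yy\quad(\yy\perp\ee),\qquad W(s)=F(s\ee),\qquad V(s)=\p_\yy^2F(s\ee),
\]
and let $\lambda(s)$ be the least eigenvalue of $V(s)$. The last hypothesis is a form of transversal stability of $I$.
\begin{itemize}
\item[(F3)] There are a positive $\varphi\in C^2([0,L])$ and an open interval $J\Subset(0,L)$, possibly empty, such that $\varphi$ is affine on $J$ and
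\begin{align}
\lambda\varphi-W'\varphi'-2W(\varphi'')^+&>0&&\text{on }(0,L)\setminus J,\label{strict}\\
\varphi(s)\,\yy\cdot\p F(\uu)-\varphi'(s)|\yy|^2\,\ee\cdot\p F(\uu)&\ge0&&\text{for }s\in\bar J\text{ and small }|\yy|.\label{cone}
\end{align}
\end{itemize}
For example, $F=(|\uu-\mathbf c_-|^2-1)^2(|\uu-\mathbf c_+|^2-1)^2$ with $|\mathbf c_+-\mathbf c_-|>2$ satisfies (F1)--(F3), with $\varphi=1$ and $J=\varnothing$. The interval $J$ is there to accommodate the region where \eqref{LPW} is constant.

For a minimal pair $(\pp^+,\pp^-)$, let $A^\pm$ be the second fundamental form of $\mm_\pm$ at $\pp^\pm$, normalized so that $A^\pm(\tau,\tau)$ is the acceleration of a geodesic. Let $\kappa_\pm$ be the least eigenvalue of $\pm\ee\cdot A^\pm$, with $\kappa_\pm=+\infty$ for a point. Thus $\kappa_\pm>0$ when the wells bend away from each other.

\begin{prop}\label{prop LPW}
Let $F$ be given by \eqref{LPW}, with $f$ smooth and non-decreasing. Then {\rm(F1)--(F3)} hold for every minimal pair such that
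\begin{equation}\label{sep}
1+L\kappa_\pm>0\quad\text{and}\quad(1+L\kappa_+)(1+L\kappa_-)>1.
\end{equation}
\end{prop}

For two curves in the plane, \eqref{sep} says exactly that the minimum of the distance between them is non-degenerate, which is the generic situation. In higher dimensions \eqref{sep} does not restrict the intrinsic geometry of the wells. Indeed, almost every height function has unique non-degenerate extrema on $\mm_\pm$, and translating $\mm_+$ far enough in such a direction gives $\kappa_\pm>0$.

Set $X=\mm\cup I$. Let $\pi_\pm:X\to\mm_\pm$ be the identity on $\mm_\pm$ and equal to $\pp^\pm$ elsewhere. Fix $w_0\in C(\T^d)$. The initial interface is the closed set $\Sigma_0=\{w_0=0\}$, which need not be regular. We consider initial data with the following properties.
\begin{itemize}
\item[(I1)] $\uu_\e^{in}\in C(\T^d;X)$, and $\Lip(\pi_\pm\circ\uu_\e^{in})\le\Lambda$ for a fixed $\Lambda>0$.
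\item[(I2)] $\pi_\pm\circ\uu_\e^{in}$ converges uniformly to a map $\uu^{in}_\pm$. Each compact subset of $\{\pm w_0>0\}$ is mapped into $\mm_\pm$ by $\uu_\e^{in}$ when $\e$ is small.
\end{itemize}
Let $w$ be the viscosity solution of
\begin{equation}\label{levelset}
\p_tw=\Delta w-\nabla^2w\big(\tfrac{\nabla w}{|\nabla w|},\tfrac{\nabla w}{|\nabla w|}\big),\qquad w(\cdot,0)=w_0 .
\end{equation}
As in \cite{BSS}, we call the flow \emph{non-fattening} if $\{w=0\}=\p\{w>0\}=\p\{w<0\}$ in space-time. This holds for $w_0-c$ for all but countably many $c$, since a continuous function has only countably many local extreme values.

Finally, let $K\ge0$ be an upper bound for the sectional curvatures of $\mm_\pm$, with $K=0$ for curves and points. Put
\[
\Lambda_0=\max_\pm\Lip\uu_\pm^{in},\qquad T_*=(2dK\Lambda_0^2)^{-1}\in(0,\infty].
\]

\begin{theorem}\label{main thm}
Assume {\rm(F1)--(F3)} and {\rm(I1)--(I2)}. Every sequence $\e\downarrow0$ has a subsequence for which there is a partition $\T^d\times[0,T_*)=\O^+\sqcup\Gamma\sqcup\O^-$, with $\O^\pm$ relatively open, such that:
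\begin{itemize}
\item[(a)] $\{\pm w>0\}\subset\O^\pm$ for $t<T_*$. In particular $\Gamma\subset\{w=0\}$.
\item[(b)] $\uu_\e$ converges locally uniformly in $\O^\pm$ to a map $\uu^\pm$ into $\mm_\pm$, and $\dist(\uu_\e,I)\to0$ locally uniformly on $\Gamma$.
\item[(c)] $\uu^\pm$ is a smooth harmonic map heat flow in $\O^\pm\cap\{t>0\}$. Its extension by $\pp^\pm$ outside $\O^\pm$ is continuous, equals $\uu_\pm^{in}$ at $t=0$, and satisfies
\begin{equation}\label{Lipbound}
\Lip\uu^\pm(\cdot,t)\le\Lambda_0(1-2dK\Lambda_0^2t)^{-1/2}.
\end{equation}
\end{itemize}
If the flow is non-fattening, then $\O^\pm=\{\pm w>0\}$ and the whole family converges.

In the following two cases $T_*$ can be enlarged, with \eqref{Lipbound} replaced by a Lipschitz bound that is locally uniform in time.
\begin{itemize}
\item[(i)] If $\uu_\pm^{in}$ take values within a small distance $a_*=a_*(F,d)$ of $\pp^\pm$, one can take $T_*=\infty$.
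\item[(ii)] If the flow is non-fattening, one can take any $T_*$ such that the problem in {\rm(c)}, posed on $\{\pm w>0\}$, has such a Lipschitz solution on $[0,T_*)$.
\end{itemize}
\end{theorem}

No bound on the energy is assumed here. With such a bound we also obtain Modica's inequality, up to a vanishing error, and the analogue of Ilmanen's theorem. Write $\mu_t^\e=\big(\frac\e2|\nabla\uu_\e|^2+\frac1\e F(\uu_\e)\big)\,dx$.

\begin{theorem}\label{thm Brakke}
Assume in addition that
\begin{equation}\label{prepared}
\uu^{in}_\e\text{ is Lipschitz},\qquad\tfrac\e2|\nabla\uu_\e^{in}|^2-\tfrac1\e F(\uu_\e^{in})\le C\e,\qquad\mu_0^\e(\T^d)\le C .
\end{equation}
Then for every $T<T_*$ and all small $\e$,
\begin{equation}\label{Modica}
\tfrac\e2|\nabla\uu_\e|^2-\tfrac1\e F(\uu_\e)\le C_T\,\e^{1/20}\qquad\text{in }\T^d\times(0,T].
\end{equation}
Along a further subsequence, $\mu_t^\e\rightharpoonup\mu_t$ for all $t<T_*$. For $t>0$ the measure $\mu_t$ is supported in the slice $\Gamma_t$, and $\mathcal H^{d-1}(\Gamma_t)\le C$. For a.e.\ $t$ it is $(d-1)$-rectifiable with mean curvature $\HH\in L^2(\mu_t)$. For smooth $\phi\ge0$ and $t_1<t_2<T_*$,
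\begin{equation}\label{Brakke}
\int\phi\,d\mu_t\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\big(\p_t\phi+\nabla\phi\cdot\HH-\phi|\HH|^2\big)\,d\mu_t\,dt .
\end{equation}
\end{theorem}

In particular, for \eqref{LPW} with two generic closed curves in the plane, both theorems hold for all time, in every space dimension and for data of any size. Under \eqref{sep} the minimal pair is isolated, so the Dirichlet condition in (c) is the minimal pair condition of \cite{LPW,Liu}. Here it holds at every point of $\Gamma$.

The theorems do not settle the global problem for all potentials. We do not treat curved connecting orbits, or continuous families of minimal pairs such as those in \cite{FLWZ}. We do not continue past a blow-up of the harmonic map flow, which \cite{Liu} does when the interface is smooth. We also make no claim about the integrality of $\mu_t$.

Every Lipschitz pair of bulk maps with the right boundary values can be realized.

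\begin{theorem}\label{thm init}
Let $\Sigma_0\neq\varnothing$, and let $\uu^{in}_\pm:\T^d\to\mm_\pm$ be Lipschitz with $\uu_\pm^{in}=\pp^\pm$ on $\{\pm w_0\le0\}$. Then there are data satisfying {\rm(I1)--(I2)}. If the $r$-neighborhood of $\Sigma_0$ has volume $O(r)$, they also satisfy \eqref{prepared}.
\end{theorem}

The proof couples two facts. First, if $\dist(\uu_\e,I)$ is of order $\e^\alpha$ near the transition layer for some $\alpha>1/2$, then $s=\uu_\e\cdot\ee$ solves the scalar Allen--Cahn equation up to a negligible force. The layer then obeys the avoidance principle of MCF. Second, the distance to a set that obeys the avoidance principle is supercaloric, however singular the set is. This is a key observation of \cite{ESS}, and we use it to produce a barrier for the bulk maps. Each fact supplies the hypothesis of the other. We break the circle by blowing up at the point and scale where the estimate is worst, in the spirit of \cite{Sim2}.

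Section \ref{sec pre} contains local estimates and the proof of Proposition \ref{prop LPW}. The avoidance principle is proved in Section \ref{sec motion}, and the blow-up argument is in Section \ref{sec est}. The three theorems are proved in Sections \ref{sec main}--\ref{sec init}.

We use the following notation. The constants $c,C>0$ never depend on $\e$.
\begin{itemize}
\item $\Box=\p_t-\Delta$. Functions on $\T^d$ are identified with their periodic lifts.
\item $|P-P'|=\max\{|x-x'|,|t-t'|^{1/2}\}$ for $P=(x,t)$ and $P'=(x',t')$.
\item $Q_r(P)$ is $B_r(x)\times(t-r^2,t]$, intersected with the time interval of the solution.
\item $s^-=0$ and $s^+=L$ are the values of $s$ at $\pp^\pm$, and $\rho=\dist(\uu,I)$.
\item $\alpha=9/10$ and $\beta=19/20$.
\end{itemize}

\section{Preliminaries}\label{sec pre}

\subsection{The potentials of Lin--Pan--Wang}

\begin{proof}[Proof of Proposition \ref{prop LPW}]
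Hypothesis (F1) is clear. By minimality, $I$ is orthogonal to $\mm_\pm$, and $\dist(s\ee,\mm_-)=s$ and $\dist(s\ee,\mm_+)=L-s$ for $s\in[0,L]$. This gives (F2).

By \eqref{sep} there is $\kappa$ with $(1+L\kappa_+)^{-1}<1+L\kappa<1+L\kappa_-$. Take $\varphi=1+\kappa s$ and $J=(\delta_0,L-\delta_0)$. Let $g=\dist(\cdot,\mm_-)$ and $0<s\le\frac32\delta_0$. Then
\[
\p g(s\ee+\yy)=\ee+\p^2g(s\ee)\yy+O(|\yy|^2).
\]
On $\ee^\perp$, the Hessian $\p^2g(s\ee)$ has eigenvalues $\kappa_i/(1+s\kappa_i)$ with $\kappa_i\ge\kappa_-$ in the tangent directions of $\mm_-$, and $1/s$ in the other directions. All of them exceed $\kappa/(1+s\kappa)=\varphi'/\varphi$. Since $\p F=2gf'(g^2)\p g$, we obtain \eqref{strict} on $(0,\delta_0]$ and \eqref{cone} on $[\delta_0,\frac32\delta_0]$.

The other end is symmetric. Indeed, $\varphi$ is a multiple of $1+\tilde\kappa(L-s)$ with $1+L\tilde\kappa=(1+L\kappa)^{-1}$, so $\tilde\kappa<\kappa_+$. Near the rest of $I$ we have $\p F=0$.
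\end{proof}

\subsection{A gradient estimate near the wells}

From now on $\uu$ solves \eqref{GL} on an interval $[0,T]$, with datum as in (I1). By (F1) and the maximum principle, $|\uu|\le C$. Let $Z$ be the closure of $\{x:\uu^{in}(x)\notin\mm\}$. Since $\uu^{in}(Z)\subset I$,
\begin{equation}\label{rho0}
\rho(x,0)\le\Lambda\dist(x,Z).
\end{equation}

Let $\Pi$ send a point near $\mm$ to its limit under the flow $\dot\uu=-\p F(\uu)$. By (F1), $\mm$ is a normally attracting manifold of equilibria, so $\Pi$ is a smooth retraction onto $\mm$ \cite{Fal}. It satisfies $\p\Pi\,\p F=0$, and for $\pp\in\mm$ the map $\p\Pi(\pp)$ is the orthogonal projection onto $T_\pp\mm$. For \eqref{LPW} it is the nearest point projection. Wherever $\uu$ is near $\mm$,
\begin{equation}\label{Pi eq}
\Box\,\Pi(\uu)=-\p^2\Pi(\uu)(\nabla\uu,\nabla\uu).
\end{equation}
The next lemma combines the Bochner inequality of Chen--Struwe \cite{CS} with the classical Bernstein argument for harmonic maps into convex balls \cite{Cheng}.

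\begin{lemma}\label{interior}
There is $a_1>0$ with the following property. Suppose that $Q_r(P)$ does not meet $Z\times\{0\}$, and that $|\uu-\pp|\le a\le a_1$ in $Q_r(P)$ for some $\pp\in\mm$. Then
\[
E:=\tfrac12|\nabla\uu|^2+\e^{-2}F(\uu)\le C(a^2r^{-2}+\Lambda^2)\quad\text{at }P.
\]
\end{lemma}

\begin{proof}
Near $\mm$ we have $\p^2F\ge-C\dist(\cdot,\mm)$ and $|\p F|\ge c\dist(\cdot,\mm)$. Hence
\[
\Box E\le-2\e^{-2}\p^2F(\nabla\uu,\nabla\uu)-\e^{-4}|\p F|^2\le CE^2 .
\]
The function $|\Pi-\pp|^2+F$ is uniformly convex near $\pp$, and its derivative along $\p F$ is $|\p F|^2\ge cF$. Its composition $h$ with $\uu$ therefore satisfies
\[
\Box h\le-cE,\qquad 0\le h\le B/2,\qquad|\nabla h|^2\le CBE,\qquad\text{where }B=Ca^2.
\]
Let $\zeta$ be a standard cut-off for the full backward cylinder of radius $r$, with $\zeta(P)=1$. Put $\Phi=\zeta^2E/(B-h)$. If $\sup\Phi$ is approached as $t\to0$, then $\Phi\le C\Lambda^2/B$.

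Otherwise consider a positive maximum of $\Phi$. There $\nabla\log E=-2\nabla\zeta/\zeta-\nabla h/(B-h)$. The two terms $|\nabla h|^2/(B-h)^2$ in $\Box\log\Phi$ cancel, so
\[
0\le\Box\log\Phi\le\frac C{\zeta^2r^2}+\frac C{\zeta r}\sqrt{\frac EB}+CE-\frac{cE}B .
\]
For small $a_1$ this gives $\Phi\le Cr^{-2}$.
\end{proof}

\subsection{The system near the segment}

By (F2), $\p_\yy F$ and its $s$-derivatives vanish on $I$. Taylor's formula gives
\begin{equation}\label{split}
\Box s+\e^{-2}W'(s)=O(\e^{-2}\rho^2),\qquad\Box\yy+\e^{-2}V(s)\yy=O(\e^{-2}\rho^2).
\end{equation}
Moreover $W''(s^\pm)>0$, $V(s^\pm)\ge0$ and $\ker V(s^\pm)=T_{\pp^\pm}\mm$. If $\bar\uu$ is the point of $I$ nearest to $\uu$, then $(\uu-\bar\uu)\cdot\p F(\bar\uu)=0$. Since $\dist(\cdot,I)$ is convex, we get
\begin{equation}\label{rho eq}
\Box\rho\le C\e^{-2}\rho\quad\text{in distributions.}
\end{equation}

A point within a small distance $a$ of both $\mm$ and $I$ is within $Ca$ of $\pp^+$ or $\pp^-$. We fix $\delta_1>0$, small compared with $a_1$, with $\dist(\mm_+,\mm_-)$, and with the intervals around $s^\pm$ on which $W$ is uniformly convex. Define the \emph{transition layer}
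\[
\LL=\{(x,t):0\le t\le T,\ \dist(\uu(x,t),\mm)\ge\delta_1\}\cup(Z\times\{0\}),
\]
and put $\dd_\LL(P)=\inf_{P'\in\LL}|P-P'|$. The complement of $\LL$ splits into two relatively open \emph{phases}, in which $\dist(\uu,\mm_\pm)<\delta_1$ respectively.

\begin{lemma}\label{tail}
Suppose $\rho\le a\le\delta_1$ in $Q_r(P)$. Then
\[
\dist(s(P),[0,L])\le C(a^2+ae^{-cr/\e}).
\]
If moreover $Q_r(P)$ lies in the phase $\pm$, then $|s(P)-s^\pm|\le C(a^2+e^{-cr/\e})$.
\end{lemma}

\begin{proof}
Let $z$ be $\dist(s,[0,L])$ in the first case and $|s-s^\pm|$ in the second. By \eqref{split}, $\Box z+c\e^{-2}z\le C\e^{-2}a^2$ in $Q_r(P)$. If the cylinder reaches $t=0$, then $z\le Ca^2$ there, because $\uu^{in}\in X$ and $\ee\perp T_{\pp^\pm}\mm$. Translate $P$ to the origin. For small $c'>0$, the function
\[
Ca^2+(\sup z)\Big(e^{-c'(t+r^2)/\e^2}+2e^{-c'r/(\sqrt d\e)}\sum_i\cosh(c'x_i/\e)\Big)
\]
is an upper barrier. In the first case $\sup z\le a$.
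\end{proof}

\subsection{The optimal profile and a weight}

Let $q$ solve $q'=\sqrt{2W(q)}$ with $q(0)=L/2$. Then $q''=W'(q)$, and $q$ tends exponentially to $s^\pm$ at $\pm\infty$.

\begin{lemma}\label{weight}
There is a positive $\omega\in C^2(0,L)$ with the following properties. It is a constant multiple of $\varphi$ on $\bar J$. It satisfies $\omega(s)\ge c\,\big|\log|s-s^\pm|\big|^\beta$ near $s^\pm$. Finally,
\begin{equation}\label{omega}
\mathcal M_g\omega:=\lambda\omega-W'\omega'-g\,\omega''>0\quad\text{for }s\in(0,L)\setminus J,\ 0\le g\le2W(s).
\end{equation}
\end{lemma}

\begin{proof}
Near the endpoints define $\omega_1$ by $\omega_1(q(\tau))=|\tau|^\beta$. For large $|\tau|$,
\[
-W'\omega_1'\ge c|\tau|^{\beta-1},\qquad-W'\omega_1'-2W\omega_1''=\beta(1-\beta)|\tau|^{\beta-2},\qquad\lambda\ge-Ce^{-c|\tau|}.
\]
Since $\mathcal M_g$ is affine in $g$, it follows that $\mathcal M_g\omega_1>0$ near the endpoints. Let $\chi$ be a cut-off supported in that region, vanishing on $\bar J$ and equal to one close to the endpoints. By \eqref{strict}, $\omega=N\varphi+\chi\omega_1$ has the required properties when $N$ is large.
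\end{proof}

We also recall Modica's inequality for ancient solutions \cite{Mod,BaGa}.

\begin{lemma}\label{ancient}
If $s:\R^d\times(-\infty,0]\to[0,L]$ solves $\Box s+W'(s)=0$, then $|\nabla s|^2\le2W(s)$.
\end{lemma}

\begin{proof}
Suppose $\Psi=\frac12|\nabla s|^2-W(s)$ has a positive supremum. After passing to a limit of translates, it is attained at $(0,0)$. Where $\nabla s\ne0$,
\[
\Box\Psi=W'(s)^2-|\nabla^2s|^2\le-2W'(s)|\nabla s|^{-2}\,\nabla s\cdot\nabla\Psi .
\]
By the strong maximum principle $\Psi(\cdot,0)$ is a positive constant. Then $|\nabla s(\cdot,0)|\ge c$ on $\R^d$, which is impossible for a bounded function.
\end{proof}

\section{Motion of the transition layer}\label{sec motion}

The results of Section \ref{sec pre} are invariant under translation and parabolic rescaling. In this section $\uu_k$ are such rescaled solutions on $\R^d\times[t_k^-,t_k^+]$, with parameters $\e_k\to0$. Either the initial time is $t_k^-=0$ for all $k$, or $t_k^-\to-\infty$. We write $t^\pm=\lim t_k^\pm$ and assume
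\begin{equation}\label{holder}
\rho_k\le C(\dd_{\LL_k}+\e_k)^\alpha .
\end{equation}

Pass to a subsequence along which $\LL_k\to\Gamma$ and, if $t^-=0$, also $Z_k\to Z_\infty$. This means that the distance functions converge locally uniformly; empty limits are allowed. After a further extraction, the complement of $\Gamma$ in $\{t^-\le t\le t^+\}$ splits into relatively open sets $\O^\pm$, near each point of which $\uu_k$ is eventually in the phase $\pm$. The function $\dd_\Gamma(x,t)=\dist(x,\Gamma_t)\in[0,\infty]$ is lower semicontinuous.

The barrier below is of the type used for the scalar equation in \cite{Chen1,ESS}.

\begin{lemma}\label{barrier}
Let $\mathcal C=\bar B\times[t_1,t_2]$, where $B$ is a ball and $t^-\le t_1\le t^+$. Let $b$ be smooth near $\mathcal C$, with $|\nabla b|=1$ and $\Box b>0$ near $\mathcal C\cap\{b=0\}$. Assume one of the following.
\begin{itemize}
\item[(i)] The part of the parabolic boundary of $\mathcal C$ where $b\le0$ and $t\le t^+$ is contained in one of $\O^\pm$.
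\item[(ii)] $t_1=t^-=0$, $b>0$ on the lateral boundary, and $\bar B\cap\{b(\cdot,0)\le0\}$ is connected and disjoint from $Z_\infty$.
\end{itemize}
Then $b\ge0$ on $\Gamma\cap\mathcal C$.
\end{lemma}

\begin{proof}
By symmetry, and along a subsequence, we may assume that the phase occurring in (i) or (ii) is $-$. Both hypotheses persist if $t_2$ is increased slightly, so it suffices to treat points of $\Gamma$ with $t<t_2$. We drop the index $k$ and set
\begin{equation}\label{scales}
\ell=\e^{9/10},\qquad\vartheta_0=C\ell^{2\alpha}=C\e^{81/50},\qquad\vartheta=\e^{3/2}.
\end{equation}
Thus $\vartheta_0\ll\vartheta\ll\e$.

Let $\chi$ be a continuous function of $\dd_\LL$ with values in $[0,1]$, equal to $1$ for $\dd_\LL\le\ell$ and to $0$ for $\dd_\LL\ge2\ell$. Define $S=s$ on $\LL$, and $S=\chi s+(1-\chi)s^\pm$ in the phase $\pm$. This function is continuous. By \eqref{holder}, \eqref{split} and Lemma \ref{tail},
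\begin{equation}\label{S}
\begin{aligned}
S&\le L+\vartheta_0&&\text{everywhere},\\
|S-s^\pm|&\le\vartheta_0&&\text{in the phase $\pm$, where }\dd_\LL\ge\ell/2,\\
|\Box S+\e^{-2}W'(S)|&\le\e^{-2}\vartheta_0&&\text{where }\dd_\LL<\ell .
\end{aligned}
\end{equation}

Let $\bar S=q(b/\e)+\vartheta$. Near $\{b=0\}$,
\[
\Box\bar S+\e^{-2}W'(\bar S)=\e^{-1}q'\,\Box b+\e^{-2}\big(W'(q+\vartheta)-W'(q)\big).
\]
Where $q$ is close to $s^\pm$, the last term is at least $c\e^{-2}\vartheta$. Elsewhere $q'\ge c$, and the first term dominates. Away from $\{b=0\}$ the derivatives of $\bar S$ are exponentially small. Hence
\begin{equation}\label{super}
\Box\bar S+\e^{-2}W'(\bar S)\ge c\e^{-2}\vartheta\quad\text{in }\mathcal C .
\end{equation}

For a small fixed $b_*>0$, we have $S\le\vartheta_0$ on the part of the parabolic boundary where $b\le b_*$. In case (ii) this holds because $|s|\le C\rho^2$ on $\mm_-$ near $\pp^-$. Where $b\ge b_*$ we have $\bar S>L+\vartheta_0$. So $S<\bar S$ on the whole parabolic boundary.

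Suppose $P$ is a first contact point of $S$ and $\bar S$. By \eqref{S} and \eqref{super}, $\dd_\LL(P)\ge\ell$. Since $\bar S>\vartheta_0$, the point $P$ lies in the phase $+$. Hence $|\bar S(P)-L|\le\vartheta_0$, which gives $0\le b(P)\le C\e|\log\e|$. In particular $P$ stays away from the lateral boundary. Move from $P$ by $\ell/2$ in the direction $-\nabla b$, at the same time. At the new point $b<0$, so $\bar S\le L/2+\vartheta$, while $S\ge L-\vartheta_0$ by \eqref{S}. This is a contradiction.

Thus $S<\bar S$ in $\mathcal C\cap\{t\le t_k^+\}$. At points where $\dist(\uu,\mm)\ge\delta_1$ we have $\rho\le C\e^\alpha$, so $S=s\ge\delta_1/2$ and $b\ge-C\e$. The set $Z\times\{0\}$ stays away from $\mathcal C\cap\{b\le0\}$ by hypothesis. Letting $k\to\infty$ proves the lemma.
\end{proof}

\begin{corollary}\label{avoid}
\begin{itemize}
\item[(a)] If $(x,t)\in\Gamma$ and $t^-\le t'<t$, then $\dd_\Gamma(x,t')\le\sqrt{2d(t-t')}$. If $t^-=0$, then also $\dist(x,Z_\infty)\le\sqrt{2dt}$.
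\item[(b)] Let $P_0=(x_0,t_0)\in\Gamma$ with $t_0>t^-$. Let $\phi$ be smooth, with $\phi(P_0)=0$ and $\nabla\phi(P_0)\ne0$, and suppose $\phi\ge0$ on $\Gamma\cap\{t\le t_0\}$ near $P_0$. Then $\Box\phi+\nabla^2\phi(\nn,\nn)\le0$ at $P_0$, where $\nn=\nabla\phi/|\nabla\phi|$.
\item[(c)] Let $0<\dd_\Gamma(P_0)<\infty$ and $t_0>t^-$. If a smooth $\psi$ touches $\dd_\Gamma$ from below at $P_0$ within $\{t\le t_0\}$, then $|\nabla\psi|=1$ and $\Box\psi\ge0$ at $P_0$.
\end{itemize}
\end{corollary}

\begin{proof}
(a) If the first inequality fails, choose $R$ strictly between its two sides. Apply Lemma \ref{barrier}(i) with $B=B_{2R}(x)$, $t_1=t'$ and
\[
b(y,\tau)=|y-x|-\big(R^2-2d(\tau-t')\big)^{1/2},
\]
smoothed near $y=x$. This contradicts $b(x,t)<0$. The second inequality follows in the same way from Lemma \ref{barrier}(ii).

(b) Suppose the inequality fails. Adding $|x-x_0|^4+(t-t_0)^2$ to $\phi$, we may assume that $\phi>0$ on $\Gamma\cap\{t\le t_0\}$ near $P_0$, except at $P_0$. Let $b(\cdot,t)$ be the signed distance to $\{\phi(\cdot,t)=0\}$, with the sign of $\phi$. At $P_0$ we have $|\nabla\phi|\,\Box b=\Box\phi+\nabla^2\phi(\nn,\nn)>0$.

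Let $\mathcal C=\overline{Q_r(P_0)}$ with $r$ small. The set $(\mathcal C\cap\{b\le0\})\setminus\{P_0\}$ is connected and misses $\Gamma$, so it lies in one of $\O^\pm$. Lemma \ref{barrier}(i) therefore applies to $b-\nu$ for small $\nu>0$. This contradicts $b(P_0)=0$.

(c) Let $y_0\in\Gamma_{t_0}$ be nearest to $x_0$. Then $\psi(\cdot,t_0)\le|\cdot-y_0|$ with equality at $x_0$. Hence $\nabla\psi=(x_0-y_0)/|x_0-y_0|$ and $\nabla^2\psi(\nabla\psi,\nabla\psi)\le0$ at $P_0$. Now apply (b) at $(y_0,t_0)$ to $\phi(y,t)=|x_0-y_0|-\psi(y+x_0-y_0,t)$.
\end{proof}

\section{Estimates near the transition layer}\label{sec est}

The following alternative is the main step. It assumes nothing about the shape of $\LL$.

\begin{prop}\label{key}
There is $\eta_0=\eta_0(F,d)>0$ with the following property. Let $\uu$ solve \eqref{GL} on $\T^d\times[0,T]$ with datum as in {\rm(I1)}, and let $\LL\ne\varnothing$. Let $P$ be a maximum point of $\rho/(\dd_\LL+\e)^\alpha$, and put $r=\dd_\LL(P)+\e$. Then
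\[
\rho(P)\ge\eta_0\qquad\text{or}\qquad\rho(P)\le\Lambda r/\eta_0 .
\]
\end{prop}

\begin{proof}
Otherwise there is a sequence of counterexamples with $\eta_0=1/k$. Rescale each of them by its length $r$, and write $\dd_k=\dd_{\LL_k}$ and $a_k=\rho_k(P_k)$. Then
\begin{equation}\label{blowup}
\rho_k\le a_k(\dd_k+\e_k)^\alpha,\qquad\dd_k(P_k)+\e_k=1,\qquad a_k\to0,\qquad\Lambda_k=o(a_k).
\end{equation}
We pass to subsequences freely.

\medskip
\noindent\emph{Case 1: $\e_k\to0$.} Translate so that $P_k\to P_\infty$ and either $t_k^-=0$ or $t_k^-\to-\infty$. Section \ref{sec motion} applies, and $P_\infty$ has parabolic distance $1$ from $\Gamma$.

\emph{Step 1: Linearization.} We claim that $\yy_k/a_k$ converges locally uniformly to a continuous map $\vv$ with
\begin{equation}\label{v}
\Box\vv=0\ \text{ off }\Gamma\text{ for }t>t^-,\qquad|\vv|\le\dd_\Gamma^\alpha,\qquad|\vv(P_\infty)|=1.
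\end{equation}
Near $\Gamma$ the quotient is small by \eqref{blowup}, which also gives sublinear growth. So consider a compact subset of, say, $\O^-$. Near it $|s_k|\le C(a_k^2+e^{-c/\e_k})$ by Lemma \ref{tail}.

If $a_k\ge\e_k^3$, then $s_k=o(a_k)$ and $|\uu_k|\le Ca_k$. Lemma \ref{interior} gives $|\nabla\uu_k|\le Ca_k$ and $\dist(\uu_k,\mm)\le C\e_ka_k$. Hence $\yy_k=\Pi(\uu_k)+o(a_k)$, and $\Box\,\Pi(\uu_k)=O(a_k^2)$ by \eqref{Pi eq}.

If $a_k<\e_k^3$, then \eqref{split} gives $\Box\yy_k+\e_k^{-2}V(0)\yy_k=o(a_k)$. The components of $\yy_k$ orthogonal to $\ker V(0)$ are damped at rate $c\e_k^{-2}$, and their initial values are $O(a_k^2)$. They are therefore $o(a_k)$, by the barrier in Lemma \ref{tail}. The remaining component solves the heat equation up to $o(a_k)$.

In both regimes, interior and initial estimates for the heat equation give convergence to a caloric limit. Finally $\rho_k(P_k)-|\yy_k(P_k)|=o(a_k)$ by the first part of Lemma \ref{tail}. This proves the claim.

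\emph{Step 2: A Liouville theorem.} The function $|\vv|$ vanishes on $\Gamma$, so it is subcaloric everywhere. It has sublinear growth. To contradict \eqref{v}, it is thus enough to show that $\vv$ vanishes at the initial time, or at all sufficiently negative times.

If $t^-=0$, then $Z_\infty\ne\varnothing$ by Corollary \ref{avoid}(a). Hence $\vv(\cdot,0)=0$ by \eqref{rho0} and \eqref{blowup}.

If $t^-=-\infty$, then by Corollary \ref{avoid}(a) there is $t_1$ with $\dd_\Gamma<\infty$ for all $t\le t_1$. For $\sigma,\nu>0$ consider on $\{t\le t_1\}$ the upper semicontinuous function
\[
\Phi=|\vv|-\sigma(1+\dd_\Gamma)^\beta-\nu\,\Theta,\qquad\Theta=\sqrt{1+|x|^2}+t_1-t .
\]
Suppose $\Phi$ is positive somewhere. Since $\alpha<\beta$, it then attains a positive maximum, at a point where $\vv\ne0$ and $0<\dd_\Gamma\le R(\sigma)$. Define $\psi$ near that point by
\[
\sigma(1+\psi)^\beta=|\vv|-\nu\Theta-\max\Phi .
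\]
It touches $\dd_\Gamma$ from below. By Corollary \ref{avoid}(c),
\[
\sigma\beta(1-\beta)(1+R(\sigma))^{\beta-2}\le\Box\big(\sigma(1+\psi)^\beta\big)=\Box(|\vv|-\nu\Theta)\le C\nu .
\]
This is false for small $\nu$. Letting $\nu\to0$ and then $\sigma\to0$ gives $\vv=0$ for $t\le t_1$.

\medskip
\noindent\emph{Case 2: $\e_k\ge c$.} Rescale again so that $\e_k=1$. Then $\rho_k\le Ca_k(1+\dd_k)^\alpha$ and $\dd_k(P_k)\le C$.

\emph{Step 1: Ancient limits.} Let $P_k'=(x_k',t_k')$ be any points with $\dd_k(P_k')\le C$ and $\rho_k(P_k')\ge ca_k$. We claim that $t_k'-t_k^-\to\infty$.

Suppose these times are bounded. If $\dist(x_k',Z_k)$ is bounded, then \eqref{rho0} and \eqref{rho eq} give $\rho_k(P_k')\le C\Lambda_k=o(a_k)$, a contradiction. If $\dist(x_k',Z_k)\to\infty$, then the data, centered at $x_k'$, converge locally uniformly to $\pp^+$ or $\pp^-$. So do the solutions on bounded time intervals. This contradicts $\dd_k(P_k')\le C$.

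Consequently $\uu_k(P_k'+\cdot)$ converges smoothly on compact subsets of $\{t\le0\}$ to $s\ee$, with $s$ as in Lemma \ref{ancient}. In particular
\begin{equation}\label{approx Modica}
|\nabla s_k|^2\le2W(s_k)+o(1)\quad\text{at }P_k'.
\end{equation}
Moreover $0<s(0,0)<L$. Otherwise $s\equiv s^\pm$ by the strong maximum principle. Then $\uu_k(P_k'+\cdot)\to\pp^\pm$ also for bounded positive times, again contradicting $\dd_k(P_k')\le C$. In particular $s_k(P_k)$ stays in a compact subset of $(0,L)$.

\emph{Step 2: A weighted maximum.} For small $\sigma>0$ and large $R=R(\sigma)$, set
\[
\mathcal R_k=\{\dd_k\le R,\ \sigma\le s_k\le L-\sigma\},\qquad M_k=\max_{\mathcal R_k}\frac{|\yy_k|}{\omega(s_k)},
\]
with $\omega$ from Lemma \ref{weight}. On $\mathcal R_k$ we have $\rho_k=|\yy_k|=O(a_k)$. By Lemma \ref{tail}, $\dd_k\le C|\log\sigma|<R$ on $\mathcal R_k$ for large $k$. Since $P_k\in\mathcal R_k$, we have $M_k\ge c_0a_k$ with $c_0$ independent of $\sigma$.

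Where $s_k\in\{\sigma,L-\sigma\}$, the quotient is at most $Ca_k|\log\sigma|^{\alpha-\beta}$. Fix $\sigma$ so that this is less than $c_0a_k$. At the initial time $\yy_k=0$ on $\mathcal R_k$, because the data lie in $X$. Thus every maximum point is later than the initial time and lies in the relative interior of $\mathcal R_k$.

We can choose a maximum point $P_k'$ with $s_k(P_k')\notin J$. To see this, let $m$ be the maximum of $|\yy_k|/\varphi(s_k)$ on $\mathcal R_k\cap\{s_k\in\p J\}$, or $0$ if this set is empty. Put $z=|\yy_k|-m\varphi(s_k)$. At points of $\mathcal R_k$ with $s_k\in J$ and $z>0$, \eqref{cone} gives
\[
\Box z\le-\frac{\yy_k}{|\yy_k|}\cdot\p F+m\varphi'\,\ee\cdot\p F\le-\frac{\varphi'}\varphi(\ee\cdot\p F)\,z .
\]
By the maximum principle $z\le0$ on $\mathcal R_k\cap\{s_k\in J\}$. Since $\omega/\varphi$ is constant on $\bar J$, the assertion follows.

At $P_k'$ the function $|\yy_k|-M_k\omega(s_k)$ has a local maximum equal to zero. By \eqref{split}, with $g=|\nabla s_k(P_k')|^2$,
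\[
0\le\Box\big(|\yy_k|-M_k\omega(s_k)\big)\le-M_k\,\mathcal M_g\omega(s_k)+O(a_k^2).
\]
By \eqref{omega} and \eqref{approx Modica}, $\mathcal M_g\omega(s_k)$ is bounded below by a positive constant. Since $M_k\ge c_0a_k$, this is a contradiction for large $k$.
\end{proof}

\section{Proof of Theorem \ref{main thm}}\label{sec main}

We measure oscillations modulo the segment, using the pseudo-distance
\[
D(\uu,\uu')=\min\{|\uu-\uu'|,\ \dist(\uu,I)+\dist(\uu',I)\}.
\]
Fix $0<\eta<\min\{\delta_1,\eta_0/2\}$. For $r_0\in(0,1)$ consider the property
\begin{equation}\label{boot}
\dist(\uu_\e,X)\le\eta,\qquad D(\uu_\e(P),\uu_\e(P'))\le\eta\quad\text{whenever }|P-P'|\le r_0 .
\end{equation}
We first pass to the limit under this assumption. We then bound the limit independently of $r_0$, which allows us to remove the assumption.

\begin{lemma}\label{compact}
Let $\e_k\to0$. Suppose $\uu_k=\uu_{\e_k}$ satisfies \eqref{boot} on $[0,T_k]$, where $T_k\to T_\infty<\infty$. Then \eqref{holder} holds. Along a subsequence, {\rm(a)--(c)} of Theorem \ref{main thm} hold for $t<T_\infty$, except possibly \eqref{Lipbound}. The maps $\uu^\pm$ are continuous up to $T_\infty$; extend them constantly in time beyond it. Then, uniformly for $P,P'\in\T^d\times[0,T_k]$,
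\begin{equation}\label{unif}
\dist(\uu_k,X)\to0,\qquad D(\uu_k(P),\uu_k(P'))\le\sum_\pm|\uu^\pm(P)-\uu^\pm(P')|+o(1).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{boot}, $\rho_k\le\eta$ on $\LL_k$, and so $\rho_k\le2\eta<\eta_0$ where $\dd_{\LL_k}\le r_0$. If the maximum point in Proposition \ref{key} lies in this region, the maximum is at most $C\Lambda$. Otherwise it is at most $Cr_0^{-\alpha}$. This proves \eqref{holder}. Let $\Gamma$ and $\O^\pm$ be as in Section \ref{sec motion}.

On a cylinder of radius at most $r_0$ that misses $\LL_k$, \eqref{boot} confines $\uu_k$ to a ball of radius $C\delta_1\le a_1$ centered on $\mm$. By Lemma \ref{interior}, near compact subsets of $\O^\pm$ we have $|\nabla\uu_k|\le C$ and $\dist(\uu_k,\mm)\le C\e_k$. By \eqref{Pi eq}, a subsequence of $\Pi(\uu_k)$ converges locally uniformly to a map $\uu^\pm$, and the gradients converge locally uniformly for $0<t<T_\infty$. By (F1),
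\[
\Box F(\uu_k)\le-\p^2F(\nabla\uu_k,\nabla\uu_k)\le-c\,|\nabla(\uu_k-\Pi(\uu_k))|^2+C\e_k .
\]
Testing with a cut-off shows that $\nabla\uu_k\to\nabla\uu^\pm$ in $L^2_{loc}$. So $\uu^\pm$ satisfies \eqref{Pi eq}, which for maps into $\mm$ is the harmonic map heat flow. It is smooth because its gradient is locally bounded. The bound \eqref{holder} controls the region near $\Gamma$. It gives the continuity of the extensions by $\pp^\pm$, the rest of (b), and \eqref{unif}. The initial values follow from (I2).

It remains to prove (a). By Corollary \ref{avoid}(a) and (I2), the closed set $\mathcal E=\Gamma\cup\O^+$ satisfies $\mathcal E_0\subset\{w_0\ge0\}$. We claim that $\mathbf 1_{\mathcal E}$ is a viscosity subsolution of \eqref{levelset}. Only points of $\Gamma$ need to be tested. Test functions $\phi$ with $\nabla\phi\ne0$ are handled by Corollary \ref{avoid}(b). By \cite{BaGe}, the only other case to consider is $\nabla\phi=0$ and $\nabla^2\phi=0$, where we must show $\p_t\phi\le0$. This follows by evaluating $\phi$ at the earlier points of $\Gamma$ given by Corollary \ref{avoid}(a).

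The comparison principle for \eqref{levelset} \cite{CGG} now gives $\mathbf 1_{\mathcal E}\le\theta(w)$ for each continuous non-decreasing $\theta\ge0$ with $\theta(0)=1$. Hence $\mathcal E\subset\{w\ge0\}$, that is, $\{w<0\}\subset\O^-$. The other inclusion is symmetric.
\end{proof}

\begin{lemma}\label{Lipschitz}
The maps $\uu^\pm$ of Lemma \ref{compact} are Lipschitz in $x$, uniformly in $t$, and satisfy \eqref{Lipbound} as long as $2dK\Lambda_0^2t<1$. In case {\rm(i)} of Theorem \ref{main thm}, their Lipschitz constant is at most $C(1+\Lambda)$, with $C$ independent of $r_0$. If $M$ bounds the Lipschitz constant, then
\begin{equation}\label{modulus}
|\uu^\pm(P)-\uu^\pm(P')|\le C\big(M|P-P'|+M^2|P-P'|^2\big).
\end{equation}
\end{lemma}

\begin{proof}
We treat $\uu^+$. Let $z=\dist_{\mm_+}(\uu^+,\pp^+)$ be the geodesic distance. Choose $a_*\le a_1/4$ so that $\dist_{\mm_\pm}(\cdot,\pp^\pm)$ is smooth and convex on the punctured geodesic ball of radius $2a_*$. Distances in case (i) are understood to be geodesic. Then $\Box z\le0$ wherever $0<z<2a_*$.

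\emph{Step 1: A qualitative bound.} By uniform continuity there is $\varrho>0$ such that $z<2a_*$ within parabolic distance $\varrho$ of $\Gamma$. Let $A=\max\{\Lambda,\operatorname{diam}(\mm_+)/\varrho\}$. We claim that
\begin{equation}\label{zbounds}
z\le A\,\dd_\Gamma,\qquad z(x,t)\le A\big(|x-x'|^2+2d(t-t')\big)^{1/2}\quad\text{for }(x',t')\in\Gamma,\ t'\le t .
\end{equation}
The first inequality holds at $t=0$. At a positive maximum of $z-A\dd_\Gamma-\nu t$ with $\nu>0$, we would have $0<\dd_\Gamma<\varrho$ and $0<z<2a_*$. Corollary \ref{avoid}(c) would then give $\Box z\ge\nu$, which is false. The second inequality follows from the first by the same argument, since its right-hand side is supercaloric.

Let $P=(x,t)\in\O^+$. Let $r\le r_1$ be the largest radius with $Q_r(P)\subset\O^+$, where $r_1$ is so small that $\uu^+$ oscillates by at most $a_1/2$ on cylinders of that size. Lemma \ref{interior}, applied to $\uu_k$, yields
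\[
|\nabla\uu^+(P)|\le C\big(r^{-1}\operatorname{osc}_{Q_r(P)}\uu^++\Lambda\big).
\]
If $r<r_1$, then $\Gamma$ meets the closure of $Q_r(P)$. By Corollary \ref{avoid}(a), it contains a point $(x',t')$ with $|x-x'|\le Cr$ and $t'=\max\{0,t-r^2\}$. So $z\le CAr$ in $Q_r(P)$ by \eqref{zbounds}. In all cases, $|\nabla\uu^+|\le C(A+\Lambda+r_1^{-1})$.

In case (i), the maximum principle gives $z\le a_*$ everywhere. We may then take $A=\Lambda$ and $r_1=1$.

For \eqref{modulus}, we compare the values at $(x,t-r^2)$ and $(x,t)$. Over a time interval on which $B_r(x)$ stays in $\O^+$, we have $|\Box\uu^+|\le CM^2$. Averaging against a bump function on $B_r(x)$ bounds the change by $C(Mr+M^2r^2)$. At the first and last times at which $\overline{B_r(x)}$ meets the complement of $\O^+$, if there are any, $|\uu^+(x,\cdot)-\pp^+|\le Mr$. Together these give \eqref{modulus}.

\emph{Step 2: The sharp bound.} Let $l(t)=\Lip\uu^+(\cdot,t)$. Suppose $l\le M$ on $[t_0,t_1]$, and fix $\gamma>dKM^2$. We claim that
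\[
N:=\sup_{[t_0,t_1]}e^{-\gamma(t-t_0)}l(t)\le l(t_0).
\]
Suppose not. For $\varrho>0$ put
\[
\theta=\frac{\sqrt\gamma\,\varrho}{\sinh(\sqrt\gamma\,\varrho)}<1,\qquad g(\tau)=\frac{\theta\sinh(\sqrt\gamma\,\tau)}{\sqrt\gamma}.
\]
Choose $\varrho$ so small that $\theta N>l(t_0)$ and $M\varrho<2a_*$. Then $g''=\gamma g$, $g(\tau)\ge\theta\tau$ for all $\tau\ge0$, and $g(\tau)\ge\tau$ for $\tau\ge\varrho$.

By Corollary \ref{avoid}(c), $Ne^{\gamma(t-t_0)}g(\dd_\Gamma)$ is a viscosity supersolution of the heat equation in $\{0<\dd_\Gamma<\infty\}$. It dominates $z$ at time $t_0$ and where $\dd_\Gamma\ge\varrho$. As in Step 1, it therefore dominates $z$ throughout $[t_0,t_1]$.

For small $\xi\in\R^d$ let $z_\xi(x,t)=\dist_{\mm_+}(\uu^+(x+\xi,t),\uu^+(x,t))$. We have just shown that
\begin{equation}\label{twopoint}
z_\xi\le Ne^{\gamma(t-t_0)}g(|\xi|)
\end{equation}
whenever one of the two points is outside $\O^+$. It also holds at $t=t_0$. Where both points are in $\O^+$ and $z_\xi>0$, the second variation formula for length gives
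\[
\Box z_\xi\le(1+o(1))\,dKM^2z_\xi\le\gamma z_\xi\qquad\text{for small }|\xi| .
\]
By the maximum principle \eqref{twopoint} holds everywhere. Dividing by $|\xi|$ and letting $\xi\to0$ gives $N\le\theta N$, a contradiction.

Hence $\bar l(t)=\sup_{[0,t]}l$ satisfies $\bar l(t_1)\le\bar l(t_0)\exp\big(dK\bar l(t_1)^2(t_1-t_0)\big)$. So $\bar l$ is Lipschitz and $\bar l'\le dK\bar l^3$ a.e., which gives \eqref{Lipbound}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main thm}]
Suppose first that the flow is non-fattening. The sets $\O^\pm$ are open and disjoint, so (a) forces $\O^\pm=\{\pm w>0\}$. Two Lipschitz solutions $\uu,\tilde\uu$ of the problem in (c) satisfy $\Box|\uu-\tilde\uu|^2\le C|\uu-\tilde\uu|^2$ in this set and agree outside it. They therefore coincide. So the limit is unique, and in case (ii) it is the given solution.

Now fix $T<T_*$. In every case of the theorem, Lemma \ref{Lipschitz} and the preceding remark give a number $M\ge\Lambda$, \emph{independent of $r_0$}, that bounds the Lipschitz constants of all limits in Lemma \ref{compact} with $T_\infty\le T$. Choose $r_0$ so that
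\[
2C(Mr_0+M^2r_0^2)\le\eta/2,
\]
where $C\ge1$ is the constant in \eqref{modulus}.

Let $T_\e\le T$ be the largest time such that \eqref{boot} holds on $[0,T_\e]$. It is positive by (I1) and continuity. Suppose $T_{\e_k}<T$ along a sequence $\e_k\to0$. By \eqref{unif} and \eqref{modulus}, both inequalities in \eqref{boot} are strict on $[0,T_{\e_k}]$ for large $k$ in a subsequence. They then hold on a longer interval, which is a contradiction.

So \eqref{boot} holds on $[0,T]$ for all small $\e$. Lemmas \ref{compact} and \ref{Lipschitz}, with a diagonal argument as $T\uparrow T_*$, complete the proof.
\end{proof}

\section{Proof of Theorem \ref{thm Brakke}}\label{sec Brakke}

Fix $T<T_*$. By Section \ref{sec main}, \eqref{boot} and \eqref{holder} hold on $[0,T]$ for all small $\e$. We use $\ell$ and $\vartheta_0$ from \eqref{scales}.

\subsection{Modica's inequality}

Suppose $\dd_\LL\ge\ell$ at some point. If $\dd_\LL$ is small there, Lemma \ref{tail} gives $|\uu_\e-\pp^\pm|\le C\dd_\LL^\alpha$ on the cylinder of radius $\dd_\LL/2$. Otherwise we use \eqref{boot}. In both cases Lemma \ref{interior} yields
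\begin{equation}\label{outer}
|\nabla\uu_\e|^2+\e^{-2}F(\uu_\e)\le C\ell^{2\alpha-2}=C\e^{-9/50}\qquad\text{where }\dd_\LL\ge\ell .
\end{equation}
This proves \eqref{Modica} in that region.

On $\{\dd_\LL\le\ell\}$ we use a perturbed Modica function, as in \cite{Chen2}. Until the end of this subsection, derivatives are taken in the variables $x/\e$ and $t/\e^2$. We have $\rho^2\le C\vartheta_0$ on $\{\dd_\LL\le2\ell\}$. By (I1) and \eqref{prepared}, $|\nabla\yy|\le C\e$ and $|\nabla s|\le C$ initially. So \eqref{split} and the gradient estimate for the heat equation give $|\nabla s|\le C$ and $|\nabla\yy|^2\le C\vartheta_0$ on $\{\dd_\LL\le\ell\}$.

Write $\Box s+W'(s)=g$, where $g=\p_sF(s\ee)-\p_sF(s\ee+\yy)$. By (F2), $|g|+|\p_sg|\le C\rho^2$ and $|\p_\yy g|\le C\rho$. Hence
\[
|g|+|\nabla g|\le C\vartheta_0,\qquad|F(\uu_\e)-W(s)|\le C\vartheta_0 .
\]

Let $G(s)=C_1-\cosh(C_2(s-L/2))$. We choose $C_2$ and then $C_1$ so large that $G\ge1$ and $G''\le-1$ on $[-1,L+1]$, and $-W'G'\le-WG''$ on $[0,L]$. The last inequality can be arranged because $W'G'\ge0$ near the endpoints and $|W'|\le CW$ elsewhere. Set
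\[
\theta=\e^{21/20},\qquad\Psi=\tfrac12|\nabla s|^2-W(s)-\theta G(s).
\]
By \eqref{prepared} and \eqref{outer}, $\Psi\le-\theta/2$ as $t\to0$ and where $\dd_\LL=\ell$.

Suppose $\Psi$ has a first zero. There $|\nabla s|^2=2W+2\theta G\ge2\theta$. Since $\nabla\Psi=0$, also $|\nabla^2s|\ge|W'+\theta G'|$. Therefore
\begin{align*}
0\le\Box\Psi&=-|\nabla^2s|^2+(W'+\theta G')(W'-g)+\theta G''|\nabla s|^2+\nabla s\cdot\nabla g\\
&\le-\theta W'G'+\theta G''|\nabla s|^2+C\vartheta_0|\nabla s|\\
&\le-\tfrac12\theta|\nabla s|^2+C\vartheta_0|\nabla s| .
\end{align*}
Here we used $|W'|\le C\sqrt W$, and the bound $|W'(s)|\le C\vartheta_0$ for $s\notin[0,L]$ from Lemma \ref{tail}. It follows that $\theta^{3/2}\le C\vartheta_0$, which is false for small $\e$. So $\Psi<0$, and $\frac12|\nabla\uu_\e|^2-F(\uu_\e)\le C\theta$. In the original variables this is \eqref{Modica}.

\subsection{Convergence to a Brakke flow}

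With \eqref{Modica} available, we follow Ilmanen's strategy \cite{Ilm}. Define the measures
\[
\mathcal A^\e=\e\,(\p_i\uu_\e\cdot\p_j\uu_\e)_{ij}\,dx,\qquad\mathbf j^\e=\e\,(\p_i\uu_\e\cdot\p_t\uu_\e)_i\,dx .
\]
From \eqref{GL},
\begin{equation}\label{identities}
\p_t\mu^\e=\operatorname{div}\mathbf j^\e-\e|\p_t\uu_\e|^2,\qquad\operatorname{div}(\mu^\e\,\mathrm{Id}-\mathcal A^\e)=-\mathbf j^\e .
\end{equation}
By \eqref{Modica}, $\tr\mathcal A^\e-\mu^\e\le C\e^{1/20}dx$. For smooth $\phi(x)>0$, the function $t\mapsto\int\phi\,d\mu^\e_t-C_\phi t$ is non-increasing. So a subsequence of $\mu_t^\e$ converges for every $t$. By \eqref{outer}, $\mu_t$ is supported in $\Gamma_t$.

\emph{Step 1: The size of $\Gamma_t$.} Let $\mathcal G=\tau^{-(d-1)/2}e^{-|x-x_0|^2/4\tau}$ with $\tau=t_0-t$. Combining the two identities in \eqref{identities} gives Huisken's inequality
\[
\frac d{dt}\int_{\R^d}\mathcal G\,d\mu_t^\e\le\frac1{2\tau}\int_{\R^d}\mathcal G\,d(\tr\mathcal A^\e-\mu^\e)\le C\e^{1/20}\tau^{-1/2}.
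\]
Suppose $(x_0,t_0-\e^2)\in\LL$ has positive time. Since $|\nabla\uu_\e|\le C/\e$, we have $F(\uu_\e)\ge c$ on $B_{c\e}(x_0)$ at that time. Hence $\int\mathcal G\,d\mu^\e_{t_0-\e^2}\ge c$. In the limit we obtain
\[
r^{1-d}\int_{\R^d}e^{-|x-x_0|^2/4r^2}\,d\mu_{t-r^2}(x)\ge c\qquad\text{for }x_0\in\Gamma_t,\ r^2<t .
\]
With $8r^2$ in place of $4r^2$ and a smaller $c$, this holds for all $x_0$ within distance $r$ of $\Gamma_t$. Integrating in $x_0$ shows that this neighborhood has volume at most $Cr$ in $\T^d$. Hence $\mathcal H^{d-1}(\Gamma_t)\le C$. It follows that $\mu_t$ has positive upper $(d-1)$-density $\mu_t$-a.e.

\emph{Step 2: Rectifiability.} Fix $t>0$ and a subsequence along which $\int\e|\p_t\uu_\e|^2\,dx$ is bounded. By Fatou's lemma one exists for a.e.\ $t$. Extracting again, we get
\[
\mathcal A^\e\rightharpoonup(\mathrm{Id}-\mathcal B)\mu_t,\qquad\mathbf j^\e\rightharpoonup-\HH\mu_t ,
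\]
where $0\le\mathcal B\le\mathrm{Id}$ and $\tr\mathcal B\ge d-1$. By the Cauchy--Schwarz inequality and \eqref{identities}, for smooth $\phi>0$ and smooth vector fields $Y$,
\begin{equation}\label{lsc}
\int\phi|\HH|^2d\mu_t\le\liminf\int\phi\,\e|\p_t\uu_\e|^2dx,\qquad\int\mathcal B:\nabla Y\,d\mu_t=-\int\HH\cdot Y\,d\mu_t .
\end{equation}
Radial test fields give, in the sense of distributions in $r$,
\[
\frac d{dr}\frac{\mu_t(B_r)}{r^{d-1}}\ge\frac1{r^d}\int_{B_r}(\tr\mathcal B-d+1)\,d\mu_t-\frac1{r^{d-1}}\int_{B_r}|\HH|\,d\mu_t .
\]
Center the balls at a $\mu_t$-Lebesgue point of $\mathcal B$ and $\HH$ with positive upper density. Then the density exists and is positive and finite. The first term on the right is integrable in $r$, which forces $\tr\mathcal B=d-1$ at the center.

A matrix $0\le\mathcal B\le\mathrm{Id}$ of trace $d-1$ is an average of orthogonal projections onto hyperplanes. So $\mathcal B\mu_t$ comes from a $(d-1)$-varifold with positive density and mean curvature $\HH\in L^2(\mu_t)$. By Allard's rectifiability theorem \cite[Theorem 42.4]{Sim}, this varifold is rectifiable. In particular $\HH$ is determined by $\mu_t$.

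\emph{Step 3: Brakke's inequality.} For $\phi>0$ put
\[
g_\e(t)=\int\phi\,\e|\p_t\uu_\e|^2\,dx+\int\nabla\phi\cdot d\mathbf j^\e\ \ge\ c_\phi\int\e|\p_t\uu_\e|^2\,dx-C_\phi .
\]
By \eqref{identities}, $\frac d{dt}\int\phi\,d\mu_t^\e=\int\p_t\phi\,d\mu_t^\e-g_\e(t)$. When $\liminf g_\e(t)$ is finite, apply Step 2 along a subsequence that realizes it. This gives
\[
\liminf g_\e(t)\ge\int\big(\phi|\HH|^2-\nabla\phi\cdot\HH\big)\,d\mu_t .
\]
Fatou's lemma yields \eqref{Brakke} for $\phi>0$. Taking $\phi=1$ shows that $\HH\in L^2(d\mu_t\,dt)$. The case $\phi\ge0$ follows by adding a constant and letting it tend to zero. \qed

\section{Proof of Theorem \ref{thm init}: construction of initial data}\label{sec init}

Let $b$ be the distance to $\Sigma_0$, multiplied by the sign of $w_0$. It is $1$-Lipschitz. Let $\chi:\R\to[0,1]$ be smooth, equal to $0$ on $[-1,1]$ and to $1$ outside $[-2,2]$. Define
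\begin{align*}
\vv_\e^\pm&=\Pi\Big(\pp^\pm+\chi\big(\tfrac b{2\sqrt\e}\big)(\uu^{in}_\pm-\pp^\pm)\Big),\\
s_\e&=\Big(1-\chi\big(\tfrac b{\sqrt\e}\big)\Big)q\big(\tfrac b\e\big)+\chi\big(\tfrac b{\sqrt\e}\big)L\,\mathbf 1_{\{b>0\}},\\
\uu_\e^{in}&=s_\e\ee+(\vv_\e^+-\pp^+)+(\vv_\e^--\pp^-).
\end{align*}
Since $|\uu_\pm^{in}-\pp^\pm|\le\Lambda_0|b|$, the maps $\vv_\e^\pm$ are well defined for small $\e$, are uniformly Lipschitz, and converge uniformly to $\uu^{in}_\pm$. We have $\uu_\e^{in}=s_\e\ee\in I$ where $|b|\le2\sqrt\e$, and $\uu_\e^{in}=\vv_\e^\pm\in\mm_\pm$ where $\pm b\ge2\sqrt\e$. Hence $\pi_\pm\circ\uu_\e^{in}=\vv_\e^\pm$, which proves (I1) and (I2).

The quantity $\frac\e2|\nabla\uu_\e^{in}|^2-\frac1\e F(\uu^{in}_\e)$ is non-positive for $|b|\le\sqrt\e$, because $q'^2=2W(q)$. It is exponentially small for $\sqrt\e\le|b|\le2\sqrt\e$, and it is $O(\e)$ elsewhere. Finally, the energy density is at most $C\e^{-1}e^{-c|b|/\e}+C\e$. Its integral is bounded if $|\{|b|<r\}|\le Cr$. This proves \eqref{prepared}. \qed

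\end{document}
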